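# On the covering gonality of locally symmetric varieties and the moduli space of K3 surfaces

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper proves that a locally symmetric variety of higher rank and large volume cannot be covered by curves of small gonality. It also proves that the degree of irrationality of the moduli space of K3 surfaces of genus $g$ grows at least like a power of $g$. We begin with the classical case of modular curves and with what is known in higher dimension.

Let $X$ be an irreducible complex variety of dimension $n$. Its *degree of irrationality* $\operatorname{irr}(X)$ is the least degree of a dominant rational map $X\dashrightarrow\mathbb P^n$. Its *covering gonality* $\operatorname{cov.gon}(X)$ is the least gonality of the normalization of a curve through a general point. One has $\operatorname{irr}(X)\ge\operatorname{cov.gon}(X)$. The problem of estimating these invariants for moduli spaces is raised in [BDELU, §4]. In dimension one the answer is known.

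**Theorem 1** (Zograf [Z], Abramovich [A]). *The gonality of a congruence modular curve is at least a positive constant times its area.*

Write $\mathcal F_g$ for the moduli space of polarized K3 surfaces of genus $g$, and $\mathcal A_{1,d}$ for that of $(1,d)$-polarized abelian surfaces. The closest results in higher dimension are the following.

**Theorem 2.**

*a) For a fixed totally real field, the least gonality of a curve on the Hilbert modular variety of level $\Gamma_1(\mathfrak n)$ tends to infinity with the norm of $\mathfrak n$* [BT].

*b) The same holds, as $p\to\infty$, for the covers with full level $p$ structure of a variety with a quasi-finite period map* [Br].

*c) The variety $\mathcal F_g$ is of general type for $g>62$* [GHS], *and $\operatorname{irr}(\mathcal F_g)=O(g^{14+\varepsilon})$* [ABL1]. *There is also a polynomial upper bound for $\operatorname{irr}(\mathcal A_{1,d})$* [ABL2].

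Parts a) and b) concern covers of one fixed variety and do not apply to $\mathcal F_g$. To our knowledge, no lower bound tending to infinity was known for $\operatorname{irr}(\mathcal F_g)$ or $\operatorname{irr}(\mathcal A_{1,d})$.

Let $D$ be a bounded symmetric domain of dimension $n$, let $\Gamma$ be a lattice in $G=\operatorname{Aut}(D)^0$, and put $X=\Gamma\backslash D$. Torsion and cusps are allowed. The *$R$-thin part* of $X$ is the image of
$$\{x\in D\mid d(x,\gamma x)<2R\text{ for some }\gamma\in\Gamma\smallsetminus\{1\}\}.$$
Let $\eta_R$ be its volume divided by that of $X$. Our main result is the following.

**Theorem 3.** *There are constants $c,\alpha>0$, depending only on $D$, such that for every arithmetic lattice $\Gamma$ and every $R\ge1$,*
$$\operatorname{cov.gon}(X)\ \ge\ c\,\min\{e^{\alpha R},\ \eta_R^{-1/2n}\}.$$

For an even lattice $\Lambda$ of signature $(2,n)$, let $X_\Lambda$ be the quotient of its period domain by the stable orthogonal group $\widetilde O^+(\Lambda)$.

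**Theorem 4.**

*a) Suppose that $D$ is irreducible of rank at least $2$. For every $\delta$, only finitely many conjugacy classes of lattices $\Gamma\subset G$ satisfy $\operatorname{cov.gon}(\Gamma\backslash D)\le\delta$.*

*b) For every $n\ge3$ there are $c,\beta>0$ such that $\operatorname{cov.gon}(X_\Lambda)\ge c\,|\det\Lambda|^\beta$ for all even lattices $\Lambda$ of signature $(2,n)$.*

*c) There are $c,\beta>0$ such that, for all $g$ and $d$,*
$$\operatorname{irr}(\mathcal F_g)\ge\operatorname{cov.gon}(\mathcal F_g)\ge c\,g^\beta,\qquad \operatorname{irr}(\mathcal A_{1,d})\ge\operatorname{cov.gon}(\mathcal A_{1,d})\ge c\,d^\beta .$$

*Remark.* Together with Theorem 2 c), this places $\operatorname{irr}(\mathcal F_g)$ between two powers of $g$. Our exponent is small, and we do not obtain a bound linear in the volume as in Theorem 1.

*Sketch of the proof.*

A pencil of small degree on a curve $C\subset X$ gives a curve in $X\times X$ that meets the diagonal $\Delta$ very often. The idea of bounding this intersection comes from Hwang and To [HT], and is also used in [BT]. They work with an embedded tube around $\Delta$. Here no such tube exists, and the curve might lie mostly in the thin part.

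We study instead the restriction of cusp forms on $X\times X$ to a high infinitesimal neighbourhood of $\Delta$. Forms in the kernel are exponentially small on a certain tube, which gives a lower bound for the rank. This is the "forbidden region" phenomenon for partial Bergman kernels [Be, RS]. The Duistermaat–Heckman theorem shows that the volume of the tube matches the dimension of the target exactly. The restriction map is therefore surjective up to a proportion $\eta_R$.

This has two consequences. Covering curves have genus at least proportional to their degree. Moreover, by a Koszul argument, high vanishing along $\Delta$ does not force high vanishing along any other correspondence. An intersection count on $C\times C$ then gives the theorem.

*Organization of the paper.*

Chapter 1 collects the facts we need on symmetric domains, compactifications and cusp forms. Chapter 2 proves Theorem 3 and Theorem 4 a). Chapter 3 estimates the thin part of $X_\Lambda$ and completes the proof of Theorem 4.

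# Chapter 1. Preliminaries

## 1.1 Background

### 1.1.1 Covering families

Let $\delta=\operatorname{cov.gon}(X)$ and fix a projective model $X^*$ of $X$. After a base change and a shrinking of the base (see [BDELU, §1]), we have:

- a smooth projective family $\mathcal C\to B$ of connected curves, with $B$ smooth and irreducible of dimension $n-1$;
- a dominant morphism $f:\mathcal C\to X^*$, birational onto its image on a general fibre;
- a finite $B$-morphism $\pi:\mathcal C\to\mathbb P^1\times B$ of degree $\delta$.

On a fibre $C$ there is an exact sequence
$$0\to\mathcal O_C^{\,n-1}\to\Omega_{\mathcal C}|_C\to K_C\to0.\tag{1}$$
If $X'\to X$ is dominant and generically finite of degree $r$, taking images and inverse images of curves gives
$$\operatorname{cov.gon}(X)\le\operatorname{cov.gon}(X')\le r\operatorname{cov.gon}(X).\tag{2}$$

### 1.1.2 Bounded symmetric domains

We use the Harish-Chandra realization $D\subset\mathbb C^n$. The stabilizer $K$ of $0$ acts linearly and contains the scalars of modulus one. The geodesic symmetry at $0$ is $z\mapsto-z$.

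Let $\psi$ be the logarithm of the Bergman kernel on the diagonal, normalized by $\psi(0)=0$. The canonical bundle $L$ has the invariant metric $|dz|^2=e^{-\psi}$, with Chern form $\omega=\frac i{2\pi}\partial\bar\partial\psi$. Distances refer to $\omega$ and volumes to $dv=\omega^n/n!$. We put $V=\operatorname{vol}(X)$.

Every $z\in D$ is $K$-equivalent to a point $(\tanh s_1,\dots,\tanh s_r)$, with $s_i\ge0$, of a maximal polydisc. There are positive integers $p_i$, depending only on $D$, such that [FK]
$$\psi(z)=2\sum p_i\log\cosh s_i,\qquad \lambda(z):=\frac{d}{ds}\Big|_{s=0}\psi(e^{s/2}z)=\sum p_i\sinh^2s_i .\tag{3}$$
Up to constant factors, the $s_i$ are Euclidean coordinates on a maximal flat. In particular $|d\psi|$ is bounded.

Given $x,y\in D$, move their midpoint to $0$ by an element of $G$. The pair becomes $(z,-z)$, and we set
$$\mu(x,y)=2\lambda(z).$$
This is a smooth $G$-invariant function on $D\times D$.

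**Lemma 1.1.1.** *There are $c_1,\alpha>0$, depending only on $D$, such that for $R\ge1$:*

*a) if $\mu(x,y)<c_1e^{\alpha R}$, then $d(x,y)<R$;*

*b) every closed analytic curve $C$ in the ball $B(x,R)$ satisfies $\int_C\omega\ge3c_1e^{\alpha R}\operatorname{mult}_xC$.*

*Proof.* Part a) follows from (3), because $d(z,-z)$ is at most a constant times $\max s_i$.

For b), take $x=0$ and let $a(\rho)$ be the area of $C\cap B(0,\rho)$. Lelong's inequality bounds $a(1)$ below by a constant times $\operatorname{mult}_0C$. Since $|d\psi|$ is bounded, Stokes' theorem and the coarea formula give
$$a(\rho)\le c'\operatorname{length}(C\cap\partial B(0,\rho))\le c'a'(\rho)$$
for almost all $\rho$, with $c'$ depending only on $D$. Hence $a(R)\ge a(1)e^{(R-1)/c'}$. □

### 1.1.3 Compactifications

Let $\Gamma$ be arithmetic. From now on $X^*$ is the Baily–Borel compactification, on which $L$ is an ample $\mathbb Q$-line bundle. Let $X^\circ\subset X$ be the image of the points with trivial stabilizer.

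Choose a neat normal subgroup $\Gamma'$ of finite index and put $\Phi=\Gamma/\Gamma'$. Choose a smooth projective $\Phi$-equivariant toroidal compactification $Y$ of $\Gamma'\backslash D$, with normal crossing boundary $\partial$ [AMRT, P]. Put $E=\Omega_Y(\log\partial)$. We use the following results of Mumford [M, §3].

- The invariant metric on $E$ and its inverse have at most logarithmic growth along $\partial$.
- The bundle $\det E=K_Y+\partial$ is the pull-back of $L$. We denote it by $L$ as well.
- The Chern numbers of $E$ are the integrals of the invariant Chern forms.

Thus each Chern number of $E$ is $|\Phi|V$ times a constant depending only on $D$. In particular $(L^n)=n!\,V$ on $X^*$.

Let $\xi$ be the tautological class on the projective bundle $\mathbb P(E)$ of quotient lines.

**Lemma 1.1.2.** *The class $\xi$ is nef, and $H^i(Y,L^a(-\partial)\otimes\operatorname{Sym}^jE)=0$ for $i>0$, $a\ge3$ and $j\ge0$.*

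*Proof.* The bisectional curvature of $D$ is nonpositive, so the local weights of the induced metric on $\xi$ are plurisubharmonic off the boundary. They are $O(\log|\log|w||)$, where $w$ is a local equation of $\partial$. They therefore extend to plurisubharmonic functions with zero Lelong numbers. A line bundle with such a metric is nef [D, §6].

On $\mathbb P(E)$ we have
$$j\xi+aL-\partial=K_{\mathbb P(E)}+(j+n)\xi+(a-2)L.$$
The class $(j+n)\xi+(a-2)L$ is nef, and it is big because $\xi^{n-1}L^n>0$. The Kawamata–Viehweg theorem gives the vanishing. □

## 1.2 Cusp forms

Put $S_a=H^0(Y,L^a(-\partial))^\Phi$. For $a>0$ this is the space of bounded $\Gamma$-invariant holomorphic sections of $L^a$ on $D$. Indeed, a section vanishing on $\partial$ is bounded, by logarithmic growth. Conversely, finiteness of the volume forces the norm of a local generator of $K_Y+\partial$ to be unbounded near every point of $\partial$. So a bounded section, which extends to $Y$, vanishes on $\partial$.

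In what follows, $m$ runs through the large multiples of a fixed integer. We choose this integer so that $|\Phi|$ divides $m$ and $L^{m/n}$ is a very ample line bundle on $X^*$. All asymptotics are for $m\to\infty$ with $\Gamma$ fixed.

Give $S_m$ the $L^2$ product on $X$, and let $B_m=\sum|f_i|^2$ for an orthonormal basis $(f_i)$.

**Lemma 1.2.1.** *The functions $B_m/m^n$ are locally bounded on $D$, uniformly in $m$, and tend to $1$ at every point of $X^\circ$.*

*Proof.* By circular symmetry, the reproducing kernel of $L^m$ on $D$ has pointwise norm $b_m\kappa(z,x)^m$, where $\kappa$ is $G$-invariant and
$$\kappa(z,0)=e^{-\psi(z)/2},\qquad b_m^{-1}=\int_De^{-m\psi}dv\sim m^{-n}.$$
We have $\kappa<1$ off the diagonal. Also $\int_D\kappa(z,x)^2dv(x)$ is finite and independent of $z$. The sub-mean value inequality on the unit balls about the points $\gamma x$ shows that $\sum_\gamma\kappa(z,\gamma x)^2$ is bounded, uniformly in $z$ and locally uniformly in $x$.

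For $m\ge2$, the Poincaré series of the kernel at $x$ is thus an element of $S_m$. By unfolding, it represents evaluation at $x$. Hence
$$\big|B_m(x)/b_m-1\big|\le\sum_{\gamma\ne1}\kappa(x,\gamma x)^m .$$
Both assertions follow, the second by dominated convergence. □

# Chapter 2. Proof of the gonality bound

## 2.1 The jet map

Fix a positive integer $t$. Let $\mathcal P$ be the bundle of logarithmic jets of order $<tm$ of $L^m$ on $Y$. It is the dual of the sheaf of logarithmic differential operators $L^m\to\mathcal O_Y$ of order $<tm$. Off $\partial$ it is the usual jet bundle, and it has a filtration with quotients
$$L^m\otimes\operatorname{Sym}^jE,\qquad0\le j<tm .$$
Put $J_a=H^0(Y,L^a(-\partial)\otimes\mathcal P)^\Phi$ and define
$$\operatorname{ev}_a:S_a\otimes S_m\to J_a,\qquad f_1\otimes f_2\mapsto f_1\cdot\operatorname{jet}(f_2).$$
We view the elements of $S_a\otimes S_m$ as forms $F(x,y)$ on $D\times D$. The kernel of $\operatorname{ev}_a$ consists of those vanishing to order at least $tm$ along the diagonal.

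Consider the polynomial
$$p(u,t)=\frac1{|\Phi|V}\int_0^t\frac{(uL+\tau\xi)^{2n-1}}{(2n-1)!}\,d\tau .$$
It is homogeneous of degree $2n$. By §1.1.3, its coefficients are nonnegative and depend only on $D$.

**Lemma 2.1.1.** *a) For every integer $b\ge1$, we have $\dim J_{bm}=V\,p(b+1,t)\,m^{2n}+o(m^{2n})$.*

*b) The coefficient of $t^{2n}$ in $p$ is positive.*

*Proof.* a) Put $u=b+1$. By Lemma 1.1.2,
$$\dim J_{bm}=\sum_{j<tm}\dim H^0(\mathbb P(E),\,umL+j\xi-\partial)^\Phi .$$
Let $Q=\mathbb P(\mathcal O\oplus\mathcal O(\xi))$ over $\mathbb P(E)$, with tautological class $\zeta$, and put $M=uL+t\zeta$. The sum is $\dim H^0(Q,mM-\partial)^\Phi$, apart from the term $j=tm$, which is $O(m^{2n-1})$.

The class $M$ is nef, with $M^{2n}/(2n)!=|\Phi|V\,p(u,t)$. The group $\Phi$ acts faithfully on $Q$, and $|\Phi|M$ descends to $Q/\Phi$. The assertion follows from asymptotic Riemann–Roch for nef bundles on $Q/\Phi$ [L, §1.4].

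b) By Borel [Bo], $G$ contains a torsion-free cocompact lattice $\Gamma_0$. We may compute $p$ on $X_0=\Gamma_0\backslash D$. A compact Kähler manifold with nonpositive bisectional curvature and negative holomorphic sectional curvature has nef and big cotangent bundle [BKT, Theorem 1.1]. So $\xi^{2n-1}>0$. □

## 2.2 The volume of a tube around the diagonal

Put $\mathcal T_t=\{(x,y)\in D\times D\mid\mu(x,y)<t\}$.

**Proposition 2.2.1.** *For every $x\in D$, the set $\{y\mid(x,y)\in\mathcal T_t\}$ has volume $p(2,t)$.*

*Proof.* The function $\lambda$ is the moment map of the rotation $z\mapsto e^{2\pi i\theta}z$. Transporting it by $G$ gives, for each $o\in D$, the moment map $\lambda_o$ of the rotation about $o$. If $o$ is the midpoint of $x$ and $y$, then
$$\mu(x,y)=\lambda_o(x)+\lambda_o(y).$$

The geodesic symmetry at $o$ exchanges $x$ and $y$. Hence $o$ is a critical point of the function $o'\mapsto\lambda_{o'}(x)+\lambda_{o'}(y)$, and $d\mu$ may be computed with $o$ held fixed. It follows that $\mu$ is a moment map, for $\omega_1+\omega_2$, of the circle action that rotates each pair about its midpoint. This action commutes with $G$ and is free off the diagonal.

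On $\Gamma_0\backslash(D\times D)$ the function $\mu$ is proper. Its minimum locus is the diagonal $X_0$, on which the symplectic form has class $2L$. The normal bundle is $TX_0$, and the circle acts on it by scalar multiplication.

By the Duistermaat–Heckman theorem [DH, GS], the reduced space at level $\tau>0$ is the bundle of lines in $TX_0$, with symplectic class $2L+\tau\xi$. Moreover
$$\operatorname{vol}(\Gamma_0\backslash\mathcal T_t)=\int_0^t\frac{(2L+\tau\xi)^{2n-1}}{(2n-1)!}\,d\tau=\operatorname{vol}(X_0)\,p(2,t).$$
All slices of $\mathcal T_t$ have the same volume, by $G$-invariance. □

*Remark.* For the disc, $\mu(z,-z)=4|z|^2/(1-|z|^2)$. A ball of radius $d(z,-z)$ has area $2\mu+\mu^2/2$, in agreement with $p(2,t)=2t+t^2/2$.

## 2.3 The rank of the jet map

Let $q_m$ be the dimension of the cokernel of $\operatorname{ev}_m:S_m\otimes S_m\to J_m$.

**Proposition 2.3.1.** *If $R\ge1$ and $t\le c_1e^{\alpha R}$,  then*
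$$q_m\le\eta_R\,V\,p(2,t)\,m^{2n}+o(m^{2n}).$$

*Proof.* Let $\beta_m(x,y)$ be the supremum of $|F(x,y)|^2$ over the unit vectors $F\in\ker\operatorname{ev}_m$. Then
$$\operatorname{rank}\operatorname{ev}_m=\int_{X\times X}\big(B_m(x)B_m(y)-\beta_m(x,y)\big)\,dv\,dv,\tag{4}$$
and the integrand is nonnegative.

We claim that $\beta_m\to0$ at every point of $\mathcal T_t$. After conjugating $\Gamma$, we may take the point to be $(z,-z)$, with $2\lambda(z)<t$. For a unit vector $F$ in the kernel, write
$$|F(wz,-wz)|^2=|h(w)|^2e^{-2m\psi(wz)} .$$
Here $h$ is holomorphic near the closed unit disc and vanishes to order at least $tm$ at $0$.

Fix $\rho>1$ close to $1$. On the circle $|w|=\rho$, Lemma 1.2.1 gives $|F|^2=O(m^{2n})$, uniformly in $F$. By the Schwarz lemma,
$$|F(z,-z)|^2\le O(m^{2n})\exp\Big(m\big[2\psi(\rho z)-2\psi(z)-t\log\rho^2\big]\Big).$$
The bracket vanishes at $\rho=1$, and its derivative there with respect to $\log\rho^2$ is $2\lambda(z)-t<0$. This proves the claim.

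Let $U$ be the image of $\mathcal T_t$ in $X\times X$. By (4), Lemma 1.2.1 and Fatou's lemma,
$$\liminf\ m^{-2n}\operatorname{rank}\operatorname{ev}_m\ge\operatorname{vol}(U).$$
The slice of $\mathcal T_t$ at $x$ lies in $B(x,R)$, by Lemma 1.1.1 a). It therefore embeds in $X$ when $x$ is outside the $R$-thin part. Proposition 2.2.1 now gives
$$\operatorname{vol}(U)\ge(1-\eta_R)\,V\,p(2,t).$$
Comparing with Lemma 2.1.1 a) finishes the proof. □

By Lemma 2.1.1 b), the ratio $p(5,t)/p(2,t)$ tends to $1$ as $t\to\infty$. We fix a positive integer $t_0$ and a constant $0<c_2\le\frac12$, both depending only on $D$, such that
$$p(5,t_0)<\tfrac32\,p(2,t_0),\qquad n^{n+1}p(2,1)\,c_2\le\tfrac12 .$$

**Definition 2.3.1.** An integer $t\ge t_0$ is *admissible* for $X$ if, for some $R\ge1$,
$$t\le c_1e^{\alpha R}\qquad\text{and}\qquad\eta_R\le c_2\,t^{-2n}.$$

For such $t$ and $R$ we have
$$\eta_R\le\tfrac12,\qquad n^{n+1}\eta_R\,p(2,t)\le\tfrac12 .\tag{5}$$

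## 2.4 The genus of a covering curve

Consider a covering family as in §1.1.1, with general fibre $C$. Put
$$e=\deg(f^*L|_C)>0,\qquad k=\deg K_C .$$

**Proposition 2.4.1.** *If $X$ has an admissible integer, then $e\le t_0k$. In particular $k>0$.*

*Proof.* The integer $t_0$ is then admissible, and we use the jet map with $t=t_0$.

Choose general sections $\varphi,\varphi'\in H^0(X^*,L^{3m})$. Their divisors on $Y$ have no common component. We may also assume that all zeros of $f^*\varphi$ on a general fibre lie over $X^\circ$. To arrange this, it suffices that $\varphi$ does not vanish at the finitely many points of one fixed general fibre lying over $X^*\smallsetminus X^\circ$, since $\mathcal C\to B$ is proper.

Consider multiplication by $\varphi'$,
$$J_m\longrightarrow J_{4m}/\varphi J_m .$$
Every element of its kernel is divisible by $\varphi$. This kernel has dimension at least
$$2\dim J_m-\dim J_{4m}=V\big(2p(2,t_0)-p(5,t_0)\big)m^{2n}+o(m^{2n}).$$
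For large $m$ this exceeds $q_m$, by Proposition 2.3.1, (5) and the choice of $t_0$. So there is $F\in S_m\otimes S_m$ such that $\operatorname{ev}_m(F)$ is nonzero and divisible by $\varphi$.

Let $j<t_0m$ be the order of $F$ along the diagonal. The form $F$ is a section of a line bundle on $X^*\times X^*$, so we can pull it back to $\mathcal C\times\mathcal C$. Since $f$ is generically étale, the pull-back also has order $j$ along the diagonal. Its leading term is a nonzero regular section
$$\sigma\in H^0(\mathcal C,\ f^*L^{2m}\otimes\operatorname{Sym}^j\Omega_{\mathcal C}),$$
which is divisible by $f^*\varphi$ over $X^\circ$.

On a general fibre, $\sigma/f^*\varphi$ is therefore a nonzero regular section of $(f^*L^{-m}\otimes\operatorname{Sym}^j\Omega_{\mathcal C})|_C$. By (1), the bundle $\operatorname{Sym}^j\Omega_{\mathcal C}|_C$ has a filtration whose quotients are line bundles $K_C^i$ with $0\le i\le j$. Hence $me\le ik$ for some such $i$. This forces $k>0$ and $e\le t_0k$. □

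## 2.5 The multiplicity along a correspondence

In this section $t$ is admissible. We fix an irreducible closed subvariety $Z\subset X\times X$ that dominates both factors and is different from the diagonal.

**Lemma 2.5.1.** *For large $m$ and general $(x,y)\in Z$, the space $S_m$ generates the jets of order $<tm$ at $x$ and $y$ simultaneously.*

*Proof.* By (5), there is a point $x_0$ outside the $R$-thin part. The ball of radius $R$ about $x_0$ embeds in $X^\circ$. For a curve $C\subset X^*$ through $x_0$, Lemma 1.1.1 b) gives
$$L\cdot C\ge\int_{C\cap X}\omega\ge3t\operatorname{mult}_{x_0}C .$$
The first inequality holds because the metric on $L$ extends to $Y$ with plurisubharmonic weights, as in Lemma 1.1.2.

Thus the Seshadri constant of $L$ at $x_0$ is at least $3t$. Writing $E_x$ for the exceptional divisor over a point $x$, we see that $L-2tE_{x_0}$ is ample on the blow-up of $x_0$. By openness of ampleness, the same holds at all points of a dense Zariski open subset of $X^\circ$.

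Choose $(x,y)\in Z$ with $x\ne y$ and both points in this subset. The blow-up of the two points embeds in the product of the two separate blow-ups, so $L-tE_x-tE_y$ is ample on it. Apply Serre vanishing, twisting by the ideal sheaf of $X^*\smallsetminus X$. This gives the assertion at $(x,y)$ for all large $m$. For each $m$, the assertion is an open condition on $(x,y)$. □

Put $l=m/n$ and $\mathcal K=\ker\operatorname{ev}_{m+l}\subset S_{m+l}\otimes S_m$. For $x\in X^\circ$ let
$$W_x=\{F(x,\cdot)\mid F\in\mathcal K\}\subset S_m .$$

**Lemma 2.5.2.** *For general $x$, the codimension of $W_x$ in $S_m$ is at most*
$$\operatorname{rank}\mathcal P+\frac{n\,q_m}{l^n\,n!\,V}.$$

*Proof.* Take general sections $s_1,\dots,s_n\in H^0(X^*,L^l)$. Their common zero scheme $\Sigma$ consists of $l^n\,n!\,V$ reduced points of $X^\circ$.

Tensor their Koszul complex on $Y$ with $L^{m+l}(-\partial)$, and also with $L^{m+l}(-\partial)\otimes\mathcal P$. By Lemma 1.1.2, no term has higher cohomology. Taking global sections and $\Phi$-invariants gives two facts:

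(i) the evaluation map $S_{m+l}\to\bigoplus_{x\in\Sigma}L_x^{m+l}$ is surjective;

(ii) every element of $J_{m+l}$ that vanishes on $\Sigma$ lies in $\sum s_iJ_m$.

Let $H_x\subset S_m$ be the space of sections vanishing to order at least $tm$ at $x$. It contains $W_x$, and its codimension is at most $\operatorname{rank}\mathcal P$. Define
$$\mathcal M=\{F\in S_{m+l}\otimes S_m\mid F(x,\cdot)\in H_x\text{ for all }x\in\Sigma\},\qquad \mathcal M_0=\sum_i(s_iS_m)\otimes S_m .$$
Both $\mathcal K$ and $\mathcal M_0$ lie in $\mathcal M$.

By (ii), $\operatorname{ev}_{m+l}$ maps $\mathcal M$ into $\sum s_iJ_m$. It maps $\mathcal M_0$ onto $\sum s_i\operatorname{Im}(\operatorname{ev}_m)$, which has codimension at most $nq_m$ in that space. So $\mathcal K+\mathcal M_0$ has codimension at most $nq_m$ in $\mathcal M$.

By (i), the restriction $\mathcal M\to\bigoplus_{x\in\Sigma}H_x$ is surjective. It kills $\mathcal M_0$ and sends $\mathcal K$ into $\bigoplus W_x$. Therefore
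$$\sum_{x\in\Sigma}\dim(H_x/W_x)\le nq_m .$$
The stated bound thus holds at some point of $\Sigma$. It holds at a general point because $\dim W_x$ is lower semicontinuous. □

**Proposition 2.5.1.** *For large $m$, there is $F\in S_{m+l}\otimes S_m$ that has order at least $tm$ along the diagonal and order less than $m$ at a general point of $Z$.*

*Proof.* Suppose not, and take a general $(x,y)\in Z$. Every element of $W_x$ then vanishes to order at least $tm$ at $x$ and at least $m$ at $y$. By Lemma 2.5.1,
$$\operatorname{codim}W_x\ge\operatorname{rank}\mathcal P+\frac{m^n}{n!}.$$
On the other hand, Lemma 2.5.2, Proposition 2.3.1 and (5) give
$$\operatorname{codim}W_x-\operatorname{rank}\mathcal P\le\big(n^{n+1}\eta_R\,p(2,t)+o(1)\big)\frac{m^n}{n!}\le\Big(\frac12+o(1)\Big)\frac{m^n}{n!}.$$
These inequalities are incompatible for large $m$. □

## 2.6 Pencils on covering curves

**Theorem 2.6.1.** *If $t$ is admissible for $X$, then $t-1<(3t_0+1)\operatorname{cov.gon}(X)$.*

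*Proof.* Take a covering family with a pencil $\pi$ of degree $\delta=\operatorname{cov.gon}(X)$. By Proposition 2.4.1 we have $k>0$, so $\delta\ge2$.

Consider the components of $\mathcal C\times_{\mathbb P^1\times B}\mathcal C$ other than the diagonal. Each of them dominates both copies of $\mathcal C$. Its image $Z$ in $X\times X$ therefore dominates both factors, and $Z$ is not the diagonal because $f$ is birational on a general fibre. For each of these finitely many components, choose a form $F$ as in Proposition 2.5.1. Then choose a general fibre $C$.

On $C\times C$, write
$$C\times_{\mathbb P^1}C=\Delta_C+\sum T,$$
where the $T$ are distinct irreducible curves. Each $T$ has the same degree $d_T$ over the two factors. Since $\Delta_C^2=-k$,
$$\sum d_T=\delta-1,\qquad\sum T\cdot\Delta_C=2\delta+k.\tag{6}$$

Fix $T$ and pull back the corresponding form $F$ to $\mathcal C\times\mathcal C$. The map $f\times f$ is étale at a general point of $T$, so the pull-back has order $j<m$ there. Its derivatives of order $j$ define, on the normalization of $T$, a nonzero section of
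$$(f^*L^{m+l}\boxtimes f^*L^m)\otimes\operatorname{Sym}^j\Omega_{\mathcal C\times\mathcal C}.$$
These derivatives vanish to order at least $tm-j$ along the diagonal of $\mathcal C\times\mathcal C$. The ideal of that diagonal restricts on $C\times C$ to the ideal of $\Delta_C$. So the section has at least $(tm-j)(T\cdot\Delta_C)$ zeros, counted with multiplicity.

By (1), the bundle above has a filtration by line bundles of degree at most $d_T\big((2m+l)e+jk\big)$. Since $l\le m$ and $j<m$, we obtain
$$(t-1)(T\cdot\Delta_C)\le d_T(3e+k)\le(3t_0+1)\,d_T\,k,$$
where the last step uses Proposition 2.4.1. Summing over $T$ and using (6) gives
$$(t-1)(2\delta+k)\le(3t_0+1)(\delta-1)k .$$
The theorem follows. □

*Proof of Theorem 3.* Put $\tau=\min\{c_1e^{\alpha R},(c_2/\eta_R)^{1/2n}\}$. If $\tau\ge t_0$, then $\lfloor\tau\rfloor$ is admissible, and Theorem 2.6.1 gives
$$\operatorname{cov.gon}(X)\ge\frac{\tau}{3t_0+3}.$$
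If $\tau<t_0$, this inequality is trivial. □

*Proof of Theorem 4 a).* The group $G$ is simple, has trivial centre and has real rank at least $2$. Its lattices are arithmetic by Margulis' theorem. By [ABB+, Theorem 1.5], the quotients of $D$ by any sequence of pairwise non-conjugate lattices converge to $D$ in the sense of Benjamini–Schramm. This means that $\eta_R\to0$ along the sequence, for every $R$.

By Theorem 3, the lower limit of the covering gonalities is at least $c\,e^{\alpha R}$ for every $R$. It is therefore infinite. □

# Chapter 3. The thin part of an orthogonal modular variety

Let $\Lambda$ be an even lattice of signature $(2,n)$, with $n\ge3$. Put $N=n+2$ and $\mathfrak d=|\det\Lambda|$. In this chapter, all constants depend only on $n$.

Let $H$ be the identity component of $O(\Lambda_{\mathbb R})$ and put $\Gamma=\widetilde O^+(\Lambda)\cap H$. This subgroup has index at most $2$ in $\widetilde O^+(\Lambda)$. Its elements act trivially on $\Lambda^\vee/\Lambda$, so
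$$(\gamma-1)\Lambda^\vee\subset\Lambda\qquad\text{for }\gamma\in\Gamma.\tag{7}$$
We put $X=\Gamma\backslash D$.

Each $x\in D$ determines a Euclidean norm $|\cdot|_x$ on $\Lambda_{\mathbb R}$, obtained by changing the sign of the quadratic form on its negative part. For this norm, $\Lambda$ has covolume $\mathfrak d^{1/2}$, and $\Lambda^\vee$ is isometric to the Euclidean dual of $\Lambda$. Let $\ell(x)$ be the length of a shortest nonzero vector of $\Lambda$.

## 3.1 Short vectors

We use the non-divergence theorem of Kleinbock and Margulis [KM, Proposition 3.2 and Theorem 5.2], in the following form.

*There are $c_3,\theta>0$, depending only on $N$, with this property. Let $\Lambda_0\subset\mathbb R^N$ be a lattice of covolume $1$, and let $(u_s)$ be a unipotent one-parameter group. Suppose that every nonzero primitive sublattice of $\Lambda_0$ has covolume at least $1$ after applying some $u_s$ with $s\in[0,S]$. Then, for every $\varepsilon>0$, the set of $s\in[0,S]$ such that $u_s\Lambda_0$ has a nonzero vector shorter than $\varepsilon$ has measure at most $c_3\varepsilon^\theta S$.*

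The next lemma is a standard consequence.

**Lemma 3.1.1.** *The set $\{x\in X\mid\ell(x)<\varepsilon\,\mathfrak d^{1/2N}\}$ has volume at most $c_3\varepsilon^\theta V$.*

*Proof.* Fix $x_0\in D$ and a nontrivial unipotent one-parameter subgroup $(u_s)$ of $H$. For $h\in H$, the lattice $\Lambda_h=\mathfrak d^{-1/2N}h\Lambda$ has covolume $1$ for $|\cdot|_{x_0}$. We must bound the Haar probability of the set $\mathcal E\subset H/\Gamma$ where $\Lambda_h$ has a nonzero vector shorter than $\varepsilon$.

The conjugates of $(u_s)$ generate $H$, which acts irreducibly on $\Lambda_{\mathbb R}$. Hence, for a nonzero proper rational subspace $W$, the elements $h$ such that $(u_s)$ preserves $hW$ form a proper analytic subset of $H$. Almost every $h$ avoids these countably many subsets.

For such an $h$, the squared covolume of each nonzero proper primitive sublattice of $u_s\Lambda_h$ is a nonconstant polynomial in $s$. Only finitely many of these polynomials are smaller than $1$ at $s=0$. So the hypothesis of the Kleinbock–Margulis theorem holds for all large $S$, and
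$$\limsup_{S\to\infty}\frac1S\int_0^S\mathbf 1_{\mathcal E}(u_sh)\,ds\le c_3\varepsilon^\theta .$$
Integrate over $H/\Gamma$. Invariance of the measure and Fatou's lemma give the result. □

## 3.2 The injectivity radius

**Proposition 3.2.1.** *There is $c_4>0$ such that, for large $\mathfrak d$ and $R=c_4\log\mathfrak d$,*
$$\eta_R\le c_3\,\mathfrak d^{-\theta/4N}.$$

*Proof.* Apply Lemma 3.1.1 with $\varepsilon=\mathfrak d^{-1/4N}$. It then suffices to show that a point $x$ with $\ell(x)\ge\mathfrak d^{1/4N}$ is not in the $R$-thin part.

By Mahler's transference theorem [C, Chapter VIII], the lattice $\Lambda^\vee$ contains linearly independent vectors $v_1,\dots,v_N$ with $|v_i|_x\le N!/\ell(x)$.

Let $\gamma\in\Gamma$ satisfy $d(x,\gamma x)<2R$. By the Cartan decomposition, its operator norm for $|\cdot|_x$ is at most $e^{c_5R}$, for a constant $c_5$. Take $c_4=1/(4Nc_5)$. Then
$$|(\gamma-1)v_i|_x\le2\,\mathfrak d^{1/4N}\,\frac{N!}{\ell(x)}\le2\,N! ,$$
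which is smaller than $\ell(x)$ when $\mathfrak d$ is large. By (7), the vectors $(\gamma-1)v_i$ lie in $\Lambda$, so they vanish. Thus $\gamma=1$. □

*Proof of Theorem 4 b) and c).* For large $\mathfrak d$, Proposition 3.2.1 and Theorem 3, applied to the image of $\Gamma$ in $G$, give
$$\operatorname{cov.gon}(X)\ge c\,\min\{\mathfrak d^{\alpha c_4},\ \mathfrak d^{\theta/8nN}\}.$$
After decreasing $c$, this holds for every $\mathfrak d$. The map $X\to X_\Lambda$ has degree at most $2$, so b) follows from (2).

The space $\mathcal F_g$ is birational to $X_\Lambda$ for $\Lambda=U^2\oplus E_8(-1)^2\oplus\langle2-2g\rangle$ [GHS], where $U$ is the hyperbolic plane. Here $n=19$ and $\mathfrak d=2g-2$.

The space $\mathcal A_{1,d}$ maps finitely onto $X_\Lambda$ for $\Lambda=U^2\oplus\langle-2d\rangle$ [GH; ABL2, §4.1]. Here $n=3$ and $\mathfrak d=2d$. Part c) follows from b) and (2). □
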